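\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Proj}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\Flat}{\mathrm{Flat}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\tor}[1]{\|#1\|_{\mathbb{T}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
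\numberwithin{equation}{section}

\title[Smale's seventeenth problem with exchangeable coefficients]
{Smale's seventeenth problem for polynomial systems with~exchangeable~coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Smale's seventeenth problem asks for an algorithm that finds an approximate
  zero of $n$ complex polynomial equations in $n$ unknowns in polynomial time
  on average. Its known solutions need Gaussian or unitarily invariant inputs.
  We show that the homotopy algorithm of Beltr\'an and Pardo also runs in
  polynomial time on systems with discrete coefficients, such as random signs.
  For bounded degrees and for coefficients obtained by shuffling a bounded
  deterministic array, the average running time is polynomial outside an event
  of exponentially small probability. For independent coefficients and
  equations of an arbitrary common degree, the running time is polynomial with
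  probability tending to one with $n$. The main step is a polynomial lower
  bound on the smallest singular value of the Jacobian matrix at most of the
  zeros. It is obtained by extending the method of Adamczak, Chafa\"{\i} and
  Wolff for exchangeable random matrices, with an algebraic curve in place of
  the normal vector to a random hyperplane.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

Fix integers $n\ge2$ and $d_1,\ldots,d_n\ge2$. Let $\cH$ be the space of
systems $q=(q_1,\ldots,q_n)$, where $q_i$ is a complex homogeneous polynomial
of degree $d_i$ in $x=(x_0,\ldots,x_n)$, and set
\[
d=\max_i d_i,\qquad N=\binom{n+d}{d},\qquad \cB=d_1\cdots d_n .
\]
A system has between $N$ and $nN$ coefficients, and a generic system has $\cB$
zeros in the complex projective space $\Proj^n$. We represent points of
$\Proj^n$ by unit vectors. For a zero $\zeta$ of $q$, let $\sigma(q,\zeta)$ be
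the smallest of the $n$ singular values of the Jacobian matrix $Dq(\zeta)$. The
zero is simple if $\sigma(q,\zeta)>0$. A point $z$ is an \emph{approximate
zero} of $q$ if the iterates $z_k$ of the projective Newton method started at
$z$ satisfy $\dist(z_k,\zeta)\le2^{1-2^k}\dist(z,\zeta)$ for some simple zero
$\zeta$. The Weyl norm $\|q\|$ is the Hermitian norm for which the polynomials
\[
e_\alpha(x)=\sqrt{|\alpha|!/\alpha!}\;x^\alpha
\]
are orthonormal in each component. A standard Gaussian system has independent
standard complex Gaussian coordinates in this basis.

Smale's seventeenth problem \cite{Smale} asks whether an approximate zero can
be found, on average, with a number of arithmetic operations polynomial in $N$.
Following Shub and Smale \cite{SS1,SS5}, the average is usually taken over a
standard Gaussian system, and in this form the problem is solved. Beltr\'an and
Pardo \cite{BP09,BP11} gave a randomized algorithm. B\"urgisser and Cucker
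\cite{BC} gave a smoothed analysis of it, and a deterministic algorithm of
average cost $N^{\mathcal{O}(\log\log N)}$. Lairez found a deterministic
polynomial algorithm \cite{Lai17} and then a randomized quasi-linear one
\cite{Lai20}. Later work deals with structured systems of unitarily invariant
law \cite{BCL} and with real zeros of real Gaussian systems \cite{MS}.

It is natural to ask whether the answer is universal, and in particular whether
it holds for systems with small integer coefficients. The linear counterpart of
this question concerns the condition number of a random sign matrix. It was
raised by Spielman and Teng \cite{ST}, and polynomial bounds were proved in
\cite{TV09,RV08}. Much less is known for nonlinear systems. Castro, Pardo and
San Mart\'{\i}n \cite{CPS} treat rational coefficients of large height, by
comparison with the continuous case. Nguyen \cite{Nguyen} and Erg\"ur, Paouris
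and Rojas \cite{EPR} bound a condition number for real zeros under general
distributions. This condition number is a supremum over the sphere, and their
bounds grow exponentially with $n$. The smoothed analysis of \cite{BC} applies
to any input $f$ after adding Gaussian noise of size $\eta$, at a cost
polynomial in $1/\eta$. It produces a point where $f$ is polynomially small,
but it does not tell whether Newton's method converges from there. To our
knowledge, no polynomial time algorithm was known even for quadratic equations
whose coefficients are random signs.

The present work gives a positive answer for discrete coefficients, with a
randomized algorithm. We first treat systems obtained by shuffling a
deterministic array of coefficients (Theorem \ref{th:shuffled}). From this we
deduce a result for exchangeable coefficients (Theorem \ref{th:exchangeable}).
In both theorems the degrees may grow like a small power of $n$. For independent
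coefficients and a common degree, a complementary argument removes this
restriction (Theorem \ref{th:all_degrees}).

The main tool is a bound on the smallest singular value of the Jacobian matrix
at a typical zero (Theorem \ref{th:ssv}). Its proof follows the plan of
Adamczak, Chafa\"{\i} and Wolff \cite{ACW} for matrices with exchangeable
entries. They reduce to a shuffled deterministic array and freeze all columns
but one. Concentration of measure shows that the normal vector to the frozen
columns is neither nearly sparse nor nearly constant, so that shuffling the last
column spreads out its scalar product with this vector. Here the frozen
equations define a curve of exponentially large degree. We show that the
conditioning of the zeros is controlled by small ball probabilities for the last
equation along this curve. The combinatorial Central Limit Theorem used in
\cite{ACW} is too coarse for this purpose. We replace it by an inequality of
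Roos \cite{Roos} and by the least common denominator method of Rudelson and
Vershynin \cite{RV08}, with nets adapted to nearly real vectors as in
\cite{RV16}. A related denominator for permutations was introduced by Tran
\cite{Tran}. At real points the last equation is spread in one real direction
only, and we handle them by showing that a complex curve has little area near
them.

\subsection*{Main results}

For $q\in\cH$, let $\tilde q_i$ be the symmetric multilinear form associated
with $q_i$, and define
\[
\tn{q}=\sup_{|y_1|=\cdots=|y_d|=1}
\Big(\sum_{i=1}^n|\tilde q_i(y_1,\ldots,y_{d_i})|^2\Big)^{1/2}.
\]
Then $\tn{q}\le\|q\|$, and for $|x|\le1$,
\begin{equation}\label{eq:derivatives}
  |q(x)|\le\tn{q},\qquad \|Dq(x)\|\le d\,\tn{q},\qquad \|D^2q(x)\|\le d^2\tn{q}.
\end{equation}

Our model depends on a parameter $K\ge d$. We expand polynomials in a basis
$b_\alpha=\lambda_\alpha e_\alpha$, where $\lambda_\alpha\in[1/K,1]$ is
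invariant under permutations of the coordinates of $\alpha$. This includes the
Weyl basis and, if $K\ge\sqrt{d!}$, the monomial basis. Let $\cM_k$ be the set
of multi-indices of degree $k$, let $N_k=\#\cM_k$, and let $I_k=\{i:d_i=k\}$.
For each $k$ with $I_k\neq\emptyset$, let $\mathbf{a}^{(k)}$ be a deterministic
real array indexed by $I_k\times\cM_k$. Let $h\in\cH$ be a deterministic shift,
possibly zero. We assume that
\begin{itemize}
\item[(A1)] the entries of $\mathbf{a}^{(k)}$ lie in $[-1,1]$;
\item[(A2)] the empirical variance of the entries of $\mathbf{a}^{(k)}$ is at
  least $K^{-2}$;
\item[(A3)] $\tn{h}\le K\sqrt n$.
\end{itemize}
Let $\pi_k$ be independent uniform permutations of the sets $I_k\times\cM_k$.
The random system $f$ is defined by
\begin{equation}\label{eq:model}
  f_i=h_i+\sum_{\alpha\in\cM_k}X_{i\alpha}b_\alpha,
  \qquad X_{i\alpha}=\mathbf{a}^{(k)}_{\pi_k(i,\alpha)},\qquad i\in I_k .
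\end{equation}
No centering is assumed, so arrays of zeros and ones are allowed.

Our first result says that almost all zeros of $f$ are well conditioned. Let
$Z_\varepsilon(f)$ be the number of zeros $\zeta$ with
$\sigma(f,\zeta)\ge\varepsilon$. It is at most $\cB$ by B\'ezout's theorem. In
the statements below, $A\ge2$ is a sufficiently large absolute constant.

\begin{theorem}[Smallest singular value at a typical zero]\label{th:ssv}
  If $f$ is as in \eqref{eq:model} and $n\ge K^A$, then for every
  $\varepsilon>0$,
  \[
  \E\Big(1-\frac{Z_\varepsilon(f)}{\cB}\Big)\le K^An^3N\varepsilon^2+e^{-n/K^A}.
  \]
\end{theorem}

We use the algorithm of Beltr\'an and Pardo, with restarts as in \cite{LSZ}. A
\emph{run} first draws a standard Gaussian system $g$ together with a uniformly
chosen zero of $g$, which can be done in polynomial time \cite{BP11}. It then
follows this zero along the segment from $g$ to $f$ by Newton steps of adaptive
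size (see Theorem \ref{th:homotopy}). We perform independent runs until one is
completed, and we interrupt the $j$-th run after $\lceil(3/2)^j\rceil$ steps.
The output is an approximate zero of $f$. Let $T(f)\in[1,\infty]$ be the
expected total number of steps on input $f$, the expectation being over the
choices of the algorithm only. In the real number model of \cite{BP11,BC}, each
step costs a number of operations polynomial in $N$.

\begin{theorem}[Polynomial time for shuffled systems]\label{th:shuffled}
  If $f$ is as in \eqref{eq:model} and $n\ge K^A$, then
  \[
  \E\min\big(T(f),e^{n/K^A}\big)\le K^An^4N^2 .
  \]
\end{theorem}

For fixed $K$, the average running time is thus polynomial outside an event of
exponentially small probability. This is weak average polynomial time in the
sense of \cite{AL}.

Next, consider a system
\begin{equation}\label{eq:model2}
  f_i=\sum_{\alpha\in\cM_{d_i}}Y_{i\alpha}b_\alpha,
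\end{equation}
where the joint law of the real variables $Y_{i\alpha}$ is invariant under
permutations of each set $I_k\times\cM_k$. Let $s_k$ be the empirical standard
deviation of the coefficients indexed by $I_k\times\cM_k$, and let
\[
\Delta=\Big\{0<\max_{i,\alpha}|Y_{i\alpha}|\le K\min_k s_k\Big\}.
\]

\begin{theorem}[Polynomial time for exchangeable coefficients]
  \label{th:exchangeable}
  If $f$ is as in \eqref{eq:model2} and $n\ge K^A$, then for
  $0<t\le e^{n/K^A}$,
  \[
  \p(T(f)\ge t)\le\p(\Delta^c)+K^An^4N^2/t .
  \]
  Moreover, if the coefficients in the Weyl basis or in the monomial basis are
  i.i.d.\ with a bounded non-degenerate law, then
  \[
  \E\min(T(f),e^{cn})\le Cn^4N^2,
  \]
  where $C,c>0$ depend only on this law and on $d$.
\end{theorem}

Our last result is uniform in the degree.

\begin{theorem}[Independent coefficients and arbitrary degree]
  \label{th:all_degrees}
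  Let $\xi$ be a bounded, centered, non-degenerate real random variable. There
  exist $C,c>0$, depending only on its law, such that for all $n\ge2$ and
  $d\ge2$ the following holds. If $d_1=\cdots=d_n=d$ and the coefficients of $f$
  in the Weyl basis are independent copies of $\xi$, then
  \[
  \p\big(T(f)>N^C\big)\le Cn^{-c}.
  \]
\end{theorem}

\subsection*{Discussion and open problems}

\subsubsection*{Exceptional inputs.}
The truncation in Theorem \ref{th:shuffled} cannot be removed. With random signs,
two equations of equal degree coincide with positive probability, and the system
then has no approximate zero at all. This event has probability $2^{-N}$ when
the degree is $d$, so our bound on the exceptional set may be far from sharp. We
have not tried to optimize the powers of $n$ and $N$.

\subsubsection*{Assumptions.}
Since $K$ may be a small power of $n$, Theorem \ref{th:exchangeable} covers
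moderately sparse coefficients and unbounded coefficients with light tails. We
do not treat systems that mix small degrees with degrees larger than $n^{1/A}$.
Theorem \ref{th:all_degrees} gives no information when $n$ stays bounded, a
regime in which $\cB$ is itself polynomial in $N$.

\subsubsection*{Other algorithms.}
The derandomization of \cite{Lai17} extracts random bits from the low order
digits of the input, and a system of signs has no such digits. We do not know a
deterministic polynomial time algorithm for our models. We do not study bit
complexity either.

\subsection*{Outline}
Section \ref{se:curves} reduces the conditioning of zeros to integrals along
curves. Section \ref{se:small_ball} proves a small ball estimate at the near
solutions of all equations but one. Theorems \ref{th:ssv}, \ref{th:shuffled},
\ref{th:exchangeable} and \ref{th:all_degrees} are proved in Sections
\ref{se:ssv}, \ref{se:shuffled}, \ref{se:exchangeable} and
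\ref{se:all_degrees}.

\subsection*{Notations.}
We put $m=n+1$. We write $\Sph$ for the unit sphere of $\C^m$, $\one$ for a
vector of ones, and $x\cdot y=\sum_lx_ly_l$ for the bilinear product. For real
$t$, let $\tor{t}=\dist(t,\Z)$. The system $q^{(i)}$ is $q$ with its $i$-th
equation removed. The letter $g$ always denotes a standard Gaussian system,
independent of $f$. The letters $C_0,c_0$ denote positive absolute constants. In
Sections \ref{se:small_ball} and \ref{se:ssv} and in the proof of Theorem
\ref{th:shuffled}, the letters $C,c,C_1,c_1$ denote positive quantities bounded
above and below by absolute powers of $K$. There we assume that $n$ exceeds a
large enough absolute power of $K$, and we say that \emph{$n$ is large}. Note
that $\log N\le K\log m$ is then much smaller than $cn$. All these constants may
change from line to line.

\section{Zeros along projective curves}\label{se:curves}

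Let $dA$ be the Fubini--Study area, normalized so that a projective line has
area $\pi$. A curve of degree $k$ then has area $\pi k$. Let $f\in\cH$ be
deterministic, $\eta>0$ and $q=f+\eta g$. By Bertini's theorem, almost surely
$q$ has $\cB$ simple zeros, and each set
\[
\Gamma_i=\{x\in\Proj^n:q^{(i)}(x)=0\}
\]
is a smooth curve of degree $\cB/d_i$. For a zero $\zeta$ of $q$, let $\tau_i$
be a unit vector orthogonal to $\zeta$ and tangent to $\Gamma_i$. For a Borel
set $E\subseteq\Proj^n$, put
\[
V_i(E)=\sum_{\zeta\in E,\ q(\zeta)=0}|Dq_i(\zeta)\tau_i|^{-2}.
\]
The next lemma combines the negative second moment identity \cite{TV10} with a
Kac--Rice formula.

\begin{lemma}[Reduction to curves]\label{le:kac_rice}
  We have
  \[
  \sum_{\zeta\in E,\ q(\zeta)=0}\sigma(q,\zeta)^{-2}\le\sum_{i=1}^nV_i(E),
  \qquad
  \E\big(V_i(E)\,\big|\,g^{(i)}\big)
  \le\frac{1}{\pi\eta^2}\int_{\Gamma_i\cap E}e^{-|f_i(x)|^2/\eta^2}dA(x).
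  \]
  In particular
  \begin{equation}\label{eq:trivial}
    \E\,\frac1\cB\sum_{q(\zeta)=0}\sigma(q,\zeta)^{-2}\le\frac{n}{\eta^2}.
  \end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:kac_rice}]
  By Euler's identity $Dq(\zeta)\zeta=0$, so $\sigma(q,\zeta)$ is the smallest
  singular value of the restriction $J$ of $Dq(\zeta)$ to $\zeta^\perp$. The
  only nonzero coordinate of $J\tau_i$ is $Dq_i(\zeta)\tau_i$. Hence
  $\|J^{-1}\|_{\HS}^2=\sum_i|Dq_i(\zeta)\tau_i|^{-2}$, which gives the first
  inequality.

  For the second one, fix $g^{(i)}$ and put $k=d_i$. By additivity and symmetry
  we may assume that $\Gamma_i\cap E$ lies in a holomorphic chart
  $s\mapsto x(s)$ with $x_0(s)=1$. Write $dA=\ell(s)^2ds$, where $ds$ is the
  Lebesgue measure on $\C$. Then $q_i(x(s))=\eta G+r(s)$, where the coefficient
  $G$ of $x_0^k$ in $g_i$ is independent of the holomorphic function $r$. At a
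  zero $\zeta=x(s)/|x(s)|$, homogeneity gives
  $|r'(s)|=|x(s)|^k\ell(s)|Dq_i(\zeta)\tau_i|$. Condition on $r$ and apply the
  area formula to the map $-r$, whose Jacobian is $|r'|^2$. Its critical values
  have measure zero, so if $\varphi$ is the density of $\eta G$,
  \[
  \E\big(V_i(E)\,\big|\,g^{(i)}\big)
  \le\int_{\{x(s)\in E\}}|x(s)|^{2k}\,\E\varphi(-r(s))\,\ell(s)^2ds .
  \]
  Now $\E\varphi(-r(s))$ is the density of $q_i(x(s))$ at $0$. After
  multiplication by $|x(s)|^{2k}$, it becomes the density at $0$ of $q_i(x)$ for
  the unit vector $x=x(s)/|x(s)|$. Since $g_i(x)$ is a standard complex Gaussian
  variable, this density is $(\pi\eta^2)^{-1}e^{-|f_i(x)|^2/\eta^2}$. Finally,
  \eqref{eq:trivial} follows from $\area(\Gamma_i)\le\pi\cB$.
\end{proof}

The distance of $x\in\Sph$ to the real points is measured by its \emph{width}
\begin{equation}\label{eq:width}
  w(x)=\min_{\phi\in\R}|\im(e^{i\phi}x)|=\sqrt{\frac{1-|x\cdot x|}{2}} .
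\end{equation}

\begin{lemma}[Area near the real points]\label{le:real}
  For every smooth projective curve $\Gamma\subset\Proj^n$ and every $t>0$,
  \[
  \area\{x\in\Gamma:w(x)\le t\}\le C_0t\area(\Gamma).
  \]
  Consequently, for $0<\eta\le1$,
  \[
  \int_\Gamma\frac{dA(x)}{\max(\eta,w(x))}
  \le\big(1+C_0\log(1/\eta)\big)\area(\Gamma).
  \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:real}]
  In $\Proj^1$, the set $\{w\le t\}$ is a band of area at most $C_0t$ around
  the great circle of real points. We reduce to this case by a random real
  projection. Let $u,v$ be independent standard Gaussian vectors in $\R^m$, and
  let $P(x)=(u\cdot x,v\cdot x)$. Almost surely $P$ induces a map
  $\Gamma\to\Proj^1$, defined outside a finite set, under which almost every
  point has at most $\deg\Gamma$ preimages. Its Jacobian at $x$ is
  $|W|^2/|P(x)|^4$, where $W=\det(P(x),P(\tau))$ and $\tau\perp x$ is a unit
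  tangent vector.

  Fix $x$ with $w(x)\le t$, and choose its phase so that $|\im x|\le t$. The
  variable $W=u^\top(x\tau^\top-\tau x^\top)v$ satisfies $\E|W|^2=2$ and
  $\E|W|^4\le36$. By the Paley--Zygmund inequality, $\p(|W|\ge1)\ge1/36$. By
  Markov's inequality, with probability at least $1/72$ we have simultaneously
  \[
  |W|\ge1,\qquad |P(x)|\le C_0,\qquad |P(\tau)|\le C_0,\qquad|\im P(x)|\le C_0t .
  \]
  In that case $|P(x)|\ge1/C_0$, the Jacobian is at least $C_0^{-4}$, and the
  image of $x$ has width at most $C_0^2t$. Integrating over $x$ and using the
  area formula, we get
  \[
  \frac{\area\{x\in\Gamma:w(x)\le t\}}{72C_0^4}
  \le\deg\Gamma\cdot\area\{y\in\Proj^1:w(y)\le C_0^2t\}.
  \]
  This proves the first claim. The integral in the second claim equals
  $\int_0^{1/\eta}\area\{x\in\Gamma:w(x)<1/s\}\,ds$.
\end{proof}

\begin{lemma}[Stability of well conditioned zeros]\label{le:stability}
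  Let $p,q\in\cH$ and $\varepsilon>0$ satisfy
  $2d^2\,\tn{p}\,\tn{q}\le\varepsilon^2$. Then every zero $\zeta$ of $q$ with
  $\sigma(q,\zeta)\ge2\varepsilon$ continues to zeros $\zeta_s$ of $q+sp$,
  $0\le s\le1$, with $\sigma(q+sp,\zeta_s)\ge\varepsilon$. Distinct zeros remain
  distinct.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:stability}]
  As long as $\sigma(q+sp,\zeta_s)\ge\varepsilon$, the continuation solves
  \[
  \dot\zeta_s=-\big(D(q+sp)(\zeta_s)|_{\zeta_s^\perp}\big)^{-1}p(\zeta_s),
  \]
  so that $|\zeta_s-\zeta|\le\tn{p}/\varepsilon$. By \eqref{eq:derivatives},
  which also gives $2\varepsilon\le d\,\tn{q}$,
  \[
  \|D(q+sp)(\zeta_s)-Dq(\zeta)\|
  \le d\,\tn{p}+d^2\tn{q}\,\tn{p}/\varepsilon\le3\varepsilon/4 .
  \]
  Thus the singular value stays above $5\varepsilon/4$, and the continuation
  reaches $s=1$. Two paths of simple zeros cannot meet, by the implicit function
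  theorem.
\end{proof}

\section{Small ball probabilities at near solutions}\label{se:small_ball}

In this section $f$ is as in \eqref{eq:model}. Let $\cG$ be the $\sigma$-field
generated by the sets $\pi_{d_j}(\{j\}\times\cM_{d_j})$, $1\le j\le n$. It
records which entries are given to each equation. Conditionally on $\cG$, the
equations are independent, and each of them is a uniform shuffle of its own list
of coefficients. Let $\cF_i$ be generated by the restrictions of the
permutations to the equations $j\neq i$. Then $\cG\subseteq\cF_i$, and $f_i$ has
the same conditional law given $\cF_i$ as given $\cG$. For $x\in\Sph$ and $r>0$,
put
\[
Q_j(x,r)=\sup_{z\in\C}\p\big(|f_j(x)-z|\le r\,\big|\,\cG\big).
\]

\begin{theorem}[Small ball estimate]\label{th:small_ball}
  For each $i$ there is an event $\Omega_i\in\cF_i$ with
  $\p(\Omega_i)\ge1-e^{-cn}$ on which, for all $x\in\Sph$ and all
  $r\ge\max(e^{-cn},|f^{(i)}(x)|)$,
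  \[
  Q_i(x,r)\le\frac{Cr^2}{\max(r,w(x))}.
  \]
\end{theorem}

We use three known inequalities. The first one is derived in
\cite[Section 3]{ACW} from Talagrand's convex distance inequality for
permutations.

\begin{theorem}[Adamczak--Chafa\"{\i}--Wolff]\label{th:concentration}
  Let $X$ be a uniform shuffle of a vector in $[-1,1]^M$, and let $\varphi$ be a
  convex $1$-Lipschitz function on $\R^M$. Then for all $t>0$,
  \[
  \p(|\varphi(X)-\E\varphi(X)|\ge t)\le2e^{-c_0t^2}.
  \]
\end{theorem}

\begin{theorem}[Roos \cite{Roos}]\label{th:roos}
  Let $M\ge2$, let $t_1,\ldots,t_M,a_1,\ldots,a_M$ be real numbers, and let $\pi$
  be a uniform permutation of $\{1,\ldots,M\}$. Then
  \[
  \Big|\E\exp\Big(i\sum_jt_ja_{\pi(j)}\Big)\Big|
  \le\Big(\avg_{j\neq j',\ s\neq s'}
  \cos^2\frac{(t_j-t_{j'})(a_s-a_{s'})}{2}\Big)^{\lfloor M/2\rfloor/2},
  \]
  where $\avg$ denotes the arithmetic mean.
\end{theorem}

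The third one is Esseen's inequality in the plane \cite[Lemma 7.17]{TVbook}. For
a complex random variable $Y$ and $r>0$, it reads
\begin{equation}\label{eq:esseen}
  \sup_{z\in\C}\p(|Y-z|\le r)
  \le C_0r^2\int_{|\theta|\le1/r}|\E e^{i\re(\theta Y)}|\,d\theta .
\end{equation}

Write $f=f^\circ+u$, where $u_j=\bar a_k\sum_{\alpha\in\cM_k}b_\alpha$ for
$j\in I_k$, and $\bar a_k$ is the mean of $\mathbf{a}^{(k)}$. For $x\in\Sph$,
the vector $u(x)$ has norm at most $\sqrt{nN}$, and it lies in a fixed subspace
of dimension at most $d$.

\begin{lemma}[Multilinear norm]\label{le:norm}
  With probability at least $1-e^{-n}$, we have $\tn{f^\circ}\le C\sqrt n$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:norm}]
  By (A3), it suffices to consider $f^\circ-h$, and one degree $k$ at a time.
  For unit vectors $y_0\in\C^{I_k}$ and $y_1,\ldots,y_k\in\Sph$, the sum
  \[
  \sum_{j\in I_k}\sum_{\alpha\in\cM_k}
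  (X_{j\alpha}-\bar a_k)\,y_{0,j}\,\tilde b_\alpha(y_1,\ldots,y_k)
  \]
  is a centered affine function of $X$. It is $1$-Lipschitz, because
  $\sum_\alpha|\tilde e_\alpha(y_1,\ldots,y_k)|^2\le1$ by the Cauchy--Schwarz
  inequality. By Theorem \ref{th:concentration}, its modulus exceeds $t$ with
  probability at most $4e^{-c_0t^2}$. The norm of a $(k+1)$-linear form is at
  most twice its maximum over a product of $1/(2k+2)$-nets of the unit spheres,
  and each net needs at most $(4k+5)^{2m}$ points. A union bound with
  $t=C_0d\sqrt n$ ends the proof.
\end{proof}

Let $X$ now denote the shuffled array of a single degree. Let $U$ be a linear
map from such arrays to a Hermitian space, with $\|U\|\le1$, which vanishes on
constant arrays. If the array has $M$ entries and empirical variance $s^2$, then
the covariance matrix of $X$ is
$s^2(M\,\mathrm{Id}-\one\one^\top)/(M-1)$. Hence $\E UX=0$, and by (A2),
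$\E|v+UX|^2\ge\|U\|_{\HS}^2/K^2$ for every fixed vector $v$. By Theorem
\ref{th:concentration}, the variance of $|v+UX|$ is at most $C_0$. Applying the
same theorem again, we find that if $\|U\|_{\HS}\ge C_0K$, then
\begin{equation}\label{eq:lower}
  \p\Big(|v+UX|\le\frac{\|U\|_{\HS}}{2K}\Big)\le2e^{-c_0\|U\|_{\HS}^2/K^2}.
\end{equation}

Call an equation \emph{regular} if its list of coefficients $(a_s)$ satisfies
\[
\avg_{s\neq s'}(a_s-a_{s'})^2\ge\frac{1}{2K^2}.
\]
This property is $\cG$-measurable. Apply \eqref{eq:lower} to the map that
extracts and centers the coefficients of one equation, for which
$\|U\|_{\HS}^2=N_k-1\ge n^2/2$. We get
\begin{equation}\label{eq:regular}
  \p(\text{all equations are regular})\ge1-e^{-n}.
\end{equation}

Let $\Flat(\kappa)$ be the set of vectors of $\C^m$ that are constant outside a
set of at most $\kappa m$ coordinates. It contains both the sparse and the
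constant vectors, which are the two classes excluded in \cite[Section 4]{ACW}.

\begin{lemma}[Nearly flat vectors]\label{le:flat}
  There exist $\kappa,\rho\in[c,1/2]$ such that, for each $i$, with probability
  at least $1-e^{-cn}$ we have $|f^{(i)}(x)|\ge c\sqrt n$ for all $x\in\Sph$
  with $\dist(x,\Flat(\kappa))\le\rho$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:flat}]
  Choose $k$ such that $I=I_k\setminus\{i\}$ has at least $(n-1)/d$ elements.
  Let $\Pi$ be the orthogonal projection of $\C^I$ onto $\one^\perp$, and let
  $F(x)=\Pi(f_j(x))_{j\in I}$. For fixed $x\in\Sph$ we have $F(x)=v+UX$, where
  $U$ is as above and
  \[
  \|U\|_{\HS}^2=(\#I-1)\sum_\alpha|b_\alpha(x)|^2\ge cn .
  \]
  By \eqref{eq:lower}, $|F(x)|\ge c_1\sqrt n$ with probability at least
  $1-e^{-c_1n}$. Since $\Pi$ annihilates the contribution of $u$, the map $F$ is
  $C_1\sqrt n$-Lipschitz on the unit ball on the event of Lemma \ref{le:norm}.

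  Take $\rho=c_1/(8C_1)$. The set $\Flat(\kappa)$ is a union of
  $\binom{m}{\lfloor\kappa m\rfloor}$ subspaces of complex dimension at most
  $\kappa m+1$. So the set of vectors $x$ in the statement contains a
  $4\rho$-net of itself with at most
  \[
  \binom{m}{\lfloor\kappa m\rfloor}(5/\rho)^{2\kappa m+2}
  \]
  points. This number is at most $e^{c_1n/2}$ if $\kappa$ is a suitable negative
  power of $K$. A union bound gives $|f^{(i)}(x)|\ge|F(x)|\ge c_1\sqrt n/2$ on
  the whole set.
\end{proof}

We fix these values of $\kappa$ and $\rho$, and we set
\[
\Sph'=\{x\in\Sph:\dist(x,\Flat(\kappa))>\rho\},\qquad\gamma=\sqrt\kappa/8 .
\]
Let $\delta\in(0,1/2]$ be a parameter with $\delta^2m\ge16d$. It will later be
chosen as a negative power of $K$, and \emph{the constants in the next two
lemmas do not depend on it}. Define the denominator of $x\in\Sph$ by
\[
\Lambda(x)=\inf\Big\{|\theta|:\ \theta\in\C,\ |\re(\theta x)|\ge\gamma\sqrt m,\
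\dist\big(\re(\theta x),\Z^m+\R\one\big)\le\delta\sqrt m\Big\}.
\]
Note that $\Lambda(x)\ge\gamma\sqrt m\ge1$. Although $\Lambda$ is defined through
linear forms, it controls the equations of every degree $k\ge2$.

\begin{lemma}[Small balls via the denominator]\label{le:denominator}
  If equation $j$ is regular, $x\in\Sph'$ and $r>K/\Lambda(x)$, then
  \[
  Q_j(x,r)\le C\Big(\frac{r^2}{\max(r,w(x))}+e^{-c\delta^2n}\Big).
  \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:denominator}]
  \emph{Step 1: linear forms.} For $\theta\in\C$, let
  \[
  B(\theta)=\min_{\#J^c\le\kappa m/2}\dist\big(\re(\theta x)|_J,\R\one\big),
  \]
  where $J$ ranges over subsets of $\{0,\ldots,n\}$. Let $\theta_*$ minimize $B$
  on the unit circle. We claim that
  \begin{equation}\label{eq:direction}
    B(\theta)\ge\frac\rho2\,|\im(\theta\bar\theta_*)|
    \qquad\text{for all }\theta\in\C.
  \end{equation}
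  We may assume that $|\theta|=1$ and that the right-hand side is nonzero. Let
  $J$ be the intersection of the optimal sets for $\theta$ and $\theta_*$, so
  that $\#J^c\le\kappa m$. On $J$, both $\re(\theta x)$ and $\re(\theta_*x)$ are
  within $B(\theta)$ of a constant vector. The inverse of the real linear map
  $z\mapsto(\re(\theta z),\re(\theta_*z))$ has norm at most
  $\sqrt2/|\im(\theta\bar\theta_*)|$. Hence
  \[
  \rho<\dist(x|_J,\C\one)\le2B(\theta)/|\im(\theta\bar\theta_*)|,
  \]
  which proves \eqref{eq:direction}.

  Now let $|\theta|<\Lambda(x)$, let $s\in\R$, and let $E$ be a set of at most
  $d$ coordinates. We claim that
  \begin{equation}\label{eq:slice}
    \sum_{l\notin E}\tor{\re(\theta x_l)-s}^2
    \ge\min\Big(\frac{\delta^2m}{2},\frac{\rho^2}{8}
    \big(\im(\theta\bar\theta_*)\big)^2\Big).
  \end{equation}
  Put $y=\re(\theta x)$. If $\dist(y,\Z^m+\R\one)>\delta\sqrt m$, then the sum is
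  at least $\delta^2m-d/4\ge\delta^2m/2$. Otherwise $|y|<\gamma\sqrt m$, by the
  definition of $\Lambda(x)$. The set $J=\{l\notin E:|y_l|\le1/4\}$ then
  satisfies $\#J^c\le16\gamma^2m+d\le\kappa m/2$. For $l,l'\in J$ we have
  $\tor{y_l-y_{l'}}=|y_l-y_{l'}|$. Thus, by the triangle inequality,
  \[
  \sum_{l\in J}\tor{y_l-s}^2\ge\frac{1}{4\#J}\sum_{l,l'\in J}|y_l-y_{l'}|^2
  =\frac12\dist(y|_J,\R\one)^2\ge\frac12B(\theta)^2 ,
  \]
  and \eqref{eq:slice} follows from \eqref{eq:direction}.

  \emph{Step 2: forms of degree $k=d_j$.} Define
  \[
  \Psi(\theta)=\frac{1}{N_k}\sum_{\alpha,\alpha'\in\cM_k}
  \tor{\re\big(\theta(b_\alpha(x)-b_{\alpha'}(x))\big)}^2
  \ge\min_{s\in\R}\sum_{\alpha\in\cM_k}\tor{\re(\theta b_\alpha(x))-s}^2 .
  \]
  For $\beta\in\cM_{k-1}$ and $l$ with $\beta_l=0$, let $\beta+[l]$ be the
  multi-index of $x^\beta x_l$. By the symmetry of the weights,
  $\lambda_{\beta+[l]}$ has a value $\lambda'_\beta$ that does not depend on
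  $l$. Therefore
  \[
  \theta\,b_{\beta+[l]}(x)=\theta_\beta x_l,
  \qquad\text{where}\qquad
  \theta_\beta=\theta\lambda'_\beta\sqrt k\,e_\beta(x).
  \]
  We have $|\theta_\beta|\le K|\theta|$, and each $\alpha\in\cM_k$ arises from at
  most $k$ pairs $(\beta,l)$. Let $|\theta|<\Lambda(x)/K$. We apply
  \eqref{eq:slice} to each $\theta_\beta$, with $E$ the support of $\beta$, and
  we sum over $\beta$. This gives
  \[
  \Psi(\theta)\ge c\min\Big(\delta^2n,\sum_{\beta\in\cM_{k-1}}
  \big(\im(\theta\bar\theta_*e_\beta(x))\big)^2\Big).
  \]
  Since $\sum_\beta|e_\beta(x)|^2=1$ and
  $\sum_\beta e_\beta(x)^2=(x\cdot x)^{k-1}$, the last sum equals
  \[
  \frac12\Big(|\theta|^2-\re\big(\theta^2\bar\theta_*^2(x\cdot x)^{k-1}\big)\Big).
  \]
  This quadratic form on $\R^2$ has eigenvalues
  $\frac12(1\pm|x\cdot x|^{k-1})$. As $k\ge2$, the smaller one is at least
  $w(x)^2$, by \eqref{eq:width}. So there are orthonormal coordinates
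  $(\theta_1,\theta_2)$ on $\C$ in which
  \begin{equation}\label{eq:Psi}
    \Psi(\theta)\ge c\min\big(\delta^2n,\ \theta_1^2+w(x)^2\theta_2^2\big)
    \qquad\text{for }|\theta|<\Lambda(x)/K .
  \end{equation}

  \emph{Step 3: the characteristic function.} Let $(a_s)$ be the list of
  coefficients of equation $j$. We apply Theorem \ref{th:roos} with $M=N_k$ and
  $t_\alpha=\re(\theta b_\alpha(x))$. Since
  $\cos^2(\pi t)\le1-4\tor{t}^2$ and $\lfloor M/2\rfloor\ge(M-1)/2$, we obtain
  \[
  \big|\E\big(e^{i\re(\theta f_j(x))}\,\big|\,\cG\big)\big|
  \le\exp\Big(-\avg_{s\neq s'}\Psi\Big(\frac{a_s-a_{s'}}{2\pi}\,\theta\Big)\Big).
  \]
  By regularity and (A1), a proportion at least $1/(16K^2)$ of the pairs
  $(s,s')$ satisfy $1/(2K)\le|a_s-a_{s'}|\le2$. We keep only these pairs and use
  Jensen's inequality to move their average outside the exponential. For each
  pair we then rescale $\theta$ in \eqref{eq:esseen}. Together with
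  \eqref{eq:Psi}, this yields
  \[
  Q_j(x,r)\le Cr^2\int_{|\theta|\le1/r}e^{-c\Psi(\theta)}d\theta
  \le Ce^{-c\delta^2n}+Cr^2\min\Big(\frac1r,\frac1{w(x)}\Big). \qedhere
  \]
\end{proof}

For integer powers of two $L\ge1$ and $w\in[1/L,1]$, consider the level set
\[
S(L,w)=\big\{x\in\Sph':L\le\Lambda(x)<2L,\ \ w\le\max(w(x),1/L)<2w\big\}.
\]

\begin{lemma}[Nets for level sets]\label{le:net}
  The set $S(L,w)$ contains a $1/L$-net of itself with at most
  $CnL^3(C\delta wL^2)^m$ points.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:net}]
  Take a maximal $1/L$-separated subset of $S(L,w)$. The open balls of radius
  $1/(2L)$ around its points are disjoint, and each has volume at least
  $(c_0/(mL^2))^m$. We bound the volume of their union.

  Let $x'$ belong to the ball around $x$. There is a phase $\phi$ with
  $|\im(e^{i\phi}x)|\le2w$. There are also $\theta$ with $|\theta|<2L$ and
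  $s\in[0,1]$ such that
  \[
  |\re(\theta x)|\ge\gamma\sqrt m,\qquad
  \dist(\re(\theta x),\Z^m+s\one)\le\delta\sqrt m .
  \]
  We replace $x$ by $x'$, and we round $\phi$ to $\Z/L$, $\theta$ to $\Z+i\Z$,
  and $s$ to $\Z/m$. This moves $\re(\theta x)-s\one$ by at most $4$, and there
  are at most $C_0nL^3$ rounded triples. Write $e^{i\phi}x'=y_1+iy_2$ with
  $y_1,y_2\in\R^m$. Then $\re(\theta x')=t_1y_1+t_2y_2$, where the real numbers
  $t_1,t_2$ depend only on the rounded triple, and
  \begin{equation}\label{eq:slab}
    |y_1|\le2,\qquad|y_2|\le4w,\qquad
    \dist(t_1y_1+t_2y_2,\Z^m+s\one)\le2\delta\sqrt m .
  \end{equation}
  Moreover $2|t_1|+4w|t_2|\ge|\re(\theta x')|\ge\gamma\sqrt m/2$.

  Suppose that $2|t_1|\ge\gamma\sqrt m/4$, and fix $y_2$. Then $t_1y_1+t_2y_2$
  ranges over a ball of radius $r=2|t_1|$. The number of points of $\Z^m+s\one$
  within $2\delta\sqrt m$ of this ball is at most the volume of a ball of radius
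  $r+2\sqrt m$. A ball of radius $2\delta\sqrt m$ has volume at most
  $(C_0\delta)^m$. So the last condition in \eqref{eq:slab} holds on a proportion
  at most $(C_0\delta(1+8/\gamma))^m$ of the ball $\{|y_1|\le2\}$. If instead
  $4w|t_2|\ge\gamma\sqrt m/4$, the same argument applies to $y_2$ with $y_1$
  fixed. In both cases the set defined by \eqref{eq:slab} has volume at most
  $(C\delta w/m)^m$. Comparing volumes ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:small_ball}]
  We first exclude near solutions with a small denominator. Fix a level set
  $S(L,w)$ with $L\le e^{c_1n}$, where $c_1$ will be chosen after $\delta$. We
  require $2c_1\le c\delta^2$, with $c$ as in Lemma \ref{le:denominator}. Let
  $\mathcal N$ be the net of Lemma \ref{le:net}. Let $\mathcal N'$ be a
  $\sqrt n/L$-net of the possible values of $u^{(i)}(x)$, $x\in\Sph$, with
  $\#\mathcal N'\le(3L\sqrt N)^{2d}$.

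  Suppose that the event of Lemma \ref{le:norm} holds and that some
  $x\in S(L,w)$ satisfies $|f^{(i)}(x)|\le\sqrt n/L$. By \eqref{eq:derivatives},
  there exist $y\in\mathcal N$ and $v\in\mathcal N'$ with
  \begin{equation}\label{eq:net_event}
    \sum_{j\neq i}|f^\circ_j(y)+v_j|^2\le r^2n,\qquad r=C/L,
  \end{equation}
  and we may assume that $r>K/L$. Fix $(y,v)$ and condition on $\cG$, on the
  event that all equations are regular. The variables $W_j=f_j^\circ(y)+v_j$ are
  independent. For $t\ge r$ we have $\max(t,w(y))\ge w$ and
  $e^{-c\delta^2n}\le L^{-2}\le t^2/w$. So Lemma \ref{le:denominator} gives
  $\p(|W_j|\le t\,|\,\cG)\le Ct^2/w$ for all $t\ge r$. Integrating, we get
  \[
  \E\big(e^{-|W_j|^2/r^2}\,\big|\,\cG\big)\le\frac{C}{wL^2}.
  \]
  By Markov's inequality, \eqref{eq:net_event} has conditional probability at
  most $e^n(C/(wL^2))^{n-1}$. The union over $(y,v)$ has conditional probability
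  at most
  \[
  CnL^3(C\delta wL^2)^{n+1}(3L\sqrt N)^{2d}\,e^n\Big(\frac{C}{wL^2}\Big)^{n-1}
  \le Cn(9N)^dL^{2d+7}(C_1\delta)^n,
  \]
  where $C_1\ge1$ does not depend on $\delta$. We now choose $\delta=e^{-3}/C_1$,
  and then $c_1\le1/(20d)$ with $2c_1\le c\delta^2$. Since $n$ is large, the last
  bound is at most $e^{-2n}$. There are at most $C_0n^2$ level sets to consider.
  Using \eqref{eq:regular} and Lemmas \ref{le:norm} and \ref{le:flat}, we
  conclude that the following properties hold with probability at least
  $1-e^{-cn}$:
  \begin{itemize}
  \item all equations are regular;
  \item $|f^{(i)}(x)|\ge1$ for all $x\in\Sph\setminus\Sph'$;
  \item $|f^{(i)}(x)|>\sqrt n/\Lambda(x)$ for all $x\in\Sph'$ with
    $\Lambda(x)\le e^{c_1n}$.
  \end{itemize}
  Let $\Omega_i$ be the event that they hold. It belongs to $\cF_i$.

  On $\Omega_i$, let $x\in\Sph$ and $r\ge\max(e^{-c_1n/2},|f^{(i)}(x)|)$. If
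  $r\ge1$, the claimed bound is trivial. Otherwise $x\in\Sph'$. Whether or not
  $\Lambda(x)\le e^{c_1n}$, we have $r>K/\Lambda(x)$. So Lemma
  \ref{le:denominator} applies, and its last term is at most $e^{-2c_1n}\le r^2$.
\end{proof}

\section{Proof of Theorem \ref{th:ssv} (smallest singular value)}\label{se:ssv}

Put $R=2\sqrt{nN}$. Since $\|g\|^2$ is a sum of at most $nN$ independent
standard exponential variables, $\p(\|g\|>R)\le e^{-nN}$. Let
\[
\Omega=\Omega_1\cap\cdots\cap\Omega_n\cap\{\|g\|\le R\},
\]
so that $\p(\Omega^c)\le e^{-cn}$. Let $\eta_0=e^{-cn}$ be the lower bound on
$r$ in Theorem \ref{th:small_ball}. We may assume that $\eta_0\ge e^{-n}$. The
next lemma improves \eqref{eq:trivial} to a bound that does not blow up as the
noise decreases to $\eta_0$.

\begin{lemma}[Second moment under small noise]\label{le:second_moment}
  For every $\eta\in[\eta_0,1]$,
  \[
  \E\Big(\one_\Omega\,\frac1\cB\sum_{(f+\eta g)(\zeta)=0}
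  \sigma(f+\eta g,\zeta)^{-2}\Big)\le Cn^3N .
  \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:second_moment}]
  Fix $i$. The curve $\Gamma_i$ and the event
  $\Omega_i'=\Omega_i\cap\{\|g^{(i)}\|\le R\}$ are determined by $\cF_i$ and
  $g^{(i)}$, and $\Omega\subseteq\Omega_i'$. On $\Omega_i'$, every
  $x\in\Gamma_i$ satisfies $|f^{(i)}(x)|=\eta|g^{(i)}(x)|\le\eta R$. Covering
  the plane by discs of radius $\eta$ and applying Theorem \ref{th:small_ball}
  with $r=\eta R$, we get
  \[
  \E\big(e^{-|f_i(x)|^2/\eta^2}\,\big|\,\cF_i\big)\le C_0Q_i(x,\eta)
  \le C_0Q_i(x,\eta R)\le\frac{C\eta^2R^2}{\max(\eta,w(x))}.
  \]
  By Lemmas \ref{le:kac_rice} and \ref{le:real}, on $\Omega_i'$,
  \[
  \E\big(V_i(\Proj^n)\,\big|\,\cF_i,g^{(i)}\big)
  \le CR^2\int_{\Gamma_i}\frac{dA(x)}{\max(\eta,w(x))}\le CR^2n\cB .
  \]
  It remains to sum over $i$ and to use the first inequality of Lemma
  \ref{le:kac_rice}.
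\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ssv}]
  For a polynomial $p$ of degree $k$, the number $\|p\|^2/N_k$ is the mean of
  $|p|^2$ on $\Sph$. Hence $\|h\|\le\sqrt N\,\tn{h}$, and (A1) and (A3) give
  $\|f\|\le KR$. Put $\varepsilon_0=\eta_0^{1/4}$. Since $n$ is large, on
  $\Omega$ we have
  \begin{equation}\label{eq:small_noise}
    2d^2\,\tn{\eta_0g}\,\tn{f+\eta_0g}\le2d^2(K+1)R^2\eta_0\le\varepsilon_0^2 .
  \end{equation}
  Let $\varepsilon\ge\varepsilon_0$. By Lemma \ref{le:stability}, on $\Omega$ the
  zeros of $q=f+\eta_0g$ with $\sigma(q,\zeta)\ge2\varepsilon$ continue to
  distinct zeros of $f$ that are counted by $Z_\varepsilon(f)$. So, almost surely
  on $\Omega$,
  \[
  \cB-Z_\varepsilon(f)\le4\varepsilon^2\sum_{q(\zeta)=0}\sigma(q,\zeta)^{-2}.
  \]
  Lemma \ref{le:second_moment} now gives
  $\E(1-Z_\varepsilon(f)/\cB)\le Cn^3N\varepsilon^2+e^{-cn}$. For
  $\varepsilon<\varepsilon_0$, we use $Z_\varepsilon\ge Z_{\varepsilon_0}$ and
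  $Cn^3N\varepsilon_0^2\le e^{-cn}$.
\end{proof}

\section{Proof of Theorem \ref{th:shuffled} (polynomial time for the first model)}
\label{se:shuffled}

The condition number of a simple zero is
\[
\mu(q,\zeta)=\|q\|\,\big\|(Dq(\zeta)|_{\zeta^\perp})^{-1}
\operatorname{diag}(\sqrt{d_i})\big\|\le\frac{\sqrt d\,\|q\|}{\sigma(q,\zeta)} .
\]
We rely on the following analysis of path following, see \cite[Theorem 3.1]{BC}
and \cite{Lai17}.

\begin{theorem}[Adaptive linear homotopy]\label{th:homotopy}
  There is a routine with the following properties. Its input consists of two
  non-proportional systems $f,g$ and a simple zero $\zeta$ of $g$, and it depends
  on $f$ only through $f/\|f\|$. If it halts, it returns an approximate zero of
  $f$. If $\zeta$ continues to simple zeros $\zeta_\eta$ of $f+\eta g$ for all
  $\eta\in[0,\infty)$, then it halts after at most
  \[
  C_0\Big(1+d^{3/2}\int\mu(f+\eta g,\zeta_\eta)^2\,d\vartheta\Big)
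  \]
  steps, where $\vartheta$ is the arc length along the curve
  $\eta\mapsto(f+\eta g)/\|f+\eta g\|$.
\end{theorem}

Let $T_0$ be the number of steps of one uninterrupted run. Since
$|d\vartheta/d\eta|\le\|f\|\|g\|/\|f+\eta g\|^2$, we have
\begin{equation}\label{eq:steps}
  T_0\le C_0\Big(1+d^{5/2}\|f\|\|g\|
  \int_0^\infty\sigma(f+\eta g,\zeta_\eta)^{-2}d\eta\Big)
\end{equation}
whenever the continuation exists. The next two lemmas hold for every
deterministic input $f$.

\begin{lemma}[Law of the tracked zero]\label{le:uniform}
  Almost surely $\zeta_\eta$ is defined for all $\eta>0$. Given $g$, it is
  uniformly distributed among the $\cB$ zeros of $f+\eta g$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:uniform}]
  The systems with a zero that is not simple form a complex hypersurface
  $\Sigma\subset\cH$, of real codimension two. The image of
  $\Sigma\times(0,\infty)$ under $(q,\eta)\mapsto(q-f)/\eta$ is therefore a null
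  set. So almost surely $g\notin\Sigma$ and $f+\eta g\notin\Sigma$ for all
  $\eta>0$. Continuation is then a bijection between the zeros of $g$ and those
  of $f+\eta g$.
\end{proof}

\begin{lemma}[Restarts]\label{le:restart}
  If $t\ge1$ and $\p(T_0\le t)\ge1/2$, then $T(f)\le C_0t$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:restart}]
  Let $j_0$ be the first index with $(3/2)^{j_0}\ge t$. The runs up to $j_0$ cost
  at most $C_0t$ steps in total. Run $j_0+j$ is started with probability at most
  $2^{-j}$, and it costs at most $C_0t(3/2)^j$ steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:shuffled}]
  With the notation of Section \ref{se:ssv}, let
  \[
  \Omega^*=\Omega\cap\{\sigma(f+\eta_0g,\zeta_{\eta_0})\ge2\varepsilon_0\}.
  \]
  By Lemmas \ref{le:second_moment} and \ref{le:uniform} and Markov's inequality,
  \[
  \p\big((\Omega^*)^c\big)\le\p(\Omega^c)+Cn^3N\varepsilon_0^2\le e^{-c_1n}.
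  \]
  On $\Omega^*$, by \eqref{eq:small_noise} and Lemma \ref{le:stability}, the path
  continues down to $\eta=0$ with
  $\sigma(f+\eta g,\zeta_\eta)\ge\varepsilon_0$. So the interval $[0,\eta_0]$
  contributes at most $\eta_0/\varepsilon_0^2\le1$ to the integral in
  \eqref{eq:steps}. We use Lemma \ref{le:second_moment} on $[\eta_0,1]$ and
  \eqref{eq:trivial} on $[1,\infty)$, together with Lemma \ref{le:uniform} and
  Fubini's theorem. Since $\|f\|\|g\|\le KR^2$ on $\Omega$, we obtain
  \[
  \E(T_0\one_{\Omega^*})\le CR^2(1+n^3N+n)\le Cn^4N^2 .
  \]

  Put $M(f)=\E(T_0\one_{\Omega^*}\,|\,f)$. Outside a set of inputs of probability
  at most $4e^{-c_1n}$, we have $\p((\Omega^*)^c\,|\,f)\le1/4$. For such an
  input, Markov's inequality gives $\p(T_0\le1+4M(f)\,|\,f)\ge1/2$. Lemma
  \ref{le:restart} then gives $T(f)\le C_0(1+M(f))$. Therefore
  \[
  \E\min(T(f),e^{c_1n})\le C_0(1+\E M(f))+4\le Cn^4N^2 . \qedhere
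  \]
\end{proof}

\section{Proof of Theorem \ref{th:exchangeable} (polynomial time for the second model)}
\label{se:exchangeable}

\begin{proof}[Proof of Theorem \ref{th:exchangeable}]
  Apply independent uniform permutations to the sets $I_k\times\cM_k$. This
  changes neither the law of $f$ nor the event $\Delta$. Condition on the
  original coefficients. On $\Delta$, after division by $\max|Y_{i\alpha}|$, they
  satisfy (A1) and (A2), and this division does not change $T(f)$. Theorem
  \ref{th:shuffled} with $h=0$ therefore gives
  \begin{equation}\label{eq:mixture}
    \E\big(\one_\Delta\min(T(f),e^{n/K^A})\big)\le K^An^4N^2 .
  \end{equation}
  The first claim follows from Markov's inequality.

  Suppose now that the coefficients are i.i.d., bounded and non-degenerate. Each
  degree that occurs has at least $n^2/2$ coefficients. We apply Hoeffding's
  inequality to their first two empirical moments. It shows that there are
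  $K_0,c>0$, depending only on the law, such that
  \begin{equation}\label{eq:Delta}
    \p(\Delta^c)\le C_0d\,e^{-cn^2}\qquad\text{whenever }K\ge K_0 .
  \end{equation}
  Taking $K=\max(K_0,d!)$ in \eqref{eq:mixture} and \eqref{eq:Delta} proves the
  second claim for $n\ge K^A$. Smaller values of $n$ are absorbed in the
  constant.
\end{proof}

\section{Proof of Theorem \ref{th:all_degrees} (arbitrary degree)}
\label{se:all_degrees}

In this section $f$ is as in Theorem \ref{th:all_degrees}, and the constants
$C,c$ depend only on the law of $\xi$. We may assume that $|\xi|\le1$ and that
$n$ is larger than any given constant. Put $a=1/(2A)$.

If $d\le n^a$, we apply Theorem \ref{th:exchangeable} with $K=\max(d,K_0)$ and
$t=n^6N^2$. Here $K^A\le\sqrt n$ and $t\le N^8\le e^{\sqrt n}$. By
\eqref{eq:Delta} we get $\p(T(f)>N^8)\le C/n$. So from now on we assume that
\[
d>n^a .
\]
In this range no arithmetic information is needed. Indeed, at a point that is
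far from the sparse and from the real vectors, all the numbers $e_\alpha(x)$ are
smaller than a large negative power of $d$. We show that most zeros are such
points, using the test function
\[
\chi(x)=\sum_{l=0}^n|x_l|^4+|x\cdot x|^2,\qquad x\in\Sph .
\]
Set $\eta=d^{-B}$, where $B=5+3/a$, and let $q=f+\eta g$.

\begin{lemma}[Delocalization of the zeros]\label{le:delocalization}
  We have $\E\,\cB^{-1}\sum_{q(\zeta)=0}\chi(\zeta)\le Cn^{-c}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:delocalization}]
  We use the Poincar\'e--Lelong formula, as is customary in the study of random
  holomorphic sections \cite{SZ}. Let $\omega=dd^c\log|x|$ be the Fubini--Study
  form, normalized to have mass one on a line. Let $\mathcal V_j$ be the zero set
  of $q_1,\ldots,q_{n-j}$. Almost surely it is smooth, of dimension $j$ and
  degree $d^{n-j}$. So $\nu_j=d^{j-n}\omega^j|_{\mathcal V_j}$ is a probability
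  measure, and $\nu_0$ is uniform on the zeros of $q$.

  Let $P$ be a quadratic form, $x\in\Sph$, and $\tau\perp x$ a unit vector. The
  Levi form of $|P(x)|^2/|x|^4$ at $x$ in the direction $\tau$ is
  $|DP(x)\tau|^2-2|P(x)|^2$. Hence the Levi form of $\chi$ is
  \begin{equation}\label{eq:levi}
    4\sum_l|x_l|^2|\tau_l|^2+4|x\cdot\tau|^2-2\chi(x).
  \end{equation}
  In particular $-C_0\omega\le dd^c\chi\le C_0\omega$. Let $j\ge1$. By Stokes'
  theorem, $\int_{\mathcal V_j}dd^c\chi\wedge\omega^{j-1}=0$. This means that the
  sum of \eqref{eq:levi} over an orthonormal basis of the tangent space of
  $\mathcal V_j$ has $\nu_j$-mean zero. By Bessel's inequality, this sum is at
  most $8-2j\chi(x)$. Therefore
  \begin{equation}\label{eq:high_dimension}
    \int\chi\,d\nu_j\le4/j .
  \end{equation}

  Next, the Poincar\'e--Lelong formula on $\mathcal V_j$ gives
  \[
  \int\chi\,d\nu_{j-1}-\int\chi\,d\nu_j
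  =d^{j-n-1}\int_{\mathcal V_j}\log|q_{n-j+1}|\,dd^c\chi\wedge\omega^{j-1}
  \le\frac{C_0}{d}\int\big|\log|q_{n-j+1}|\big|\,d\nu_j ,
  \]
  where $q_{n-j+1}$ is evaluated at unit vectors. This equation is independent of
  $\mathcal V_j$. For fixed $x\in\Sph$, the variable $q_{n-j+1}(x)$ has second
  moment at most $2$ and density at most $\eta^{-2}$. So
  $\E|\log|q_{n-j+1}(x)||\le C\log d$. Summing over the last $j$ equations and
  using \eqref{eq:high_dimension}, we get
  \[
  \E\int\chi\,d\nu_0\le\frac4j+\frac{Cj\log d}{d}.
  \]
  We conclude by taking $j=\min(n,\lfloor\sqrt d\rfloor)$.
\end{proof}

\begin{lemma}[Small balls at delocalized points]\label{le:delocalized}
  There is an absolute constant $\chi_0>0$ such that, if $x\in\Sph$ and
  $\chi(x)\le\chi_0$, then $\sup_z\p(|f_i(x)-z|\le\eta)\le C\eta^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:delocalized}]
  Fix an integer $s\ge4B+5$ and put $\chi_0=1/(4s^2)$. Then $|x\cdot x|\le1/2$,
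  and $|x_l|^2\le1/(2s)$ for all $l$. So the coordinates can be split greedily
  into $s$ groups, each carrying at least $1/(2s)$ of $|x|^2$. The number
  $|e_\alpha(x)|^2$ is the probability that a multinomial vector with $d$ trials
  and weights $|x_l|^2$ equals $\alpha$. It is at most the probability that the
  $s$ group totals take prescribed values, which is at most $Cd^{-(s-1)/2}$.
  Thus $|e_\alpha(x)|\le C\eta/d$ for all $\alpha$.

  For $|\theta|\le1/\eta$, all the numbers $\re(\theta e_\alpha(x))$ therefore lie
  in a neighborhood of $0$ on which $|\E e^{it\xi}|\le e^{-ct^2}$. Moreover
  \[
  \sum_\alpha\big(\re(\theta e_\alpha(x))\big)^2
  =\frac12\Big(|\theta|^2+\re\big(\theta^2(x\cdot x)^d\big)\Big)
  \ge\frac{|\theta|^2}{4}.
  \]
  So $|\E e^{i\re(\theta f_i(x))}|\le e^{-c|\theta|^2}$, and \eqref{eq:esseen}
  ends the proof.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{th:all_degrees}]
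  Let $E=\{\chi\le\chi_0\}$. For $x\in E$, Lemma \ref{le:delocalized} gives
  $\E e^{-|f_i(x)|^2/\eta^2}\le C\eta^2$. Since $f_i$ is independent of
  $\Gamma_i$, Lemma \ref{le:kac_rice} yields
  \[
  \E\,\frac1\cB\sum_{\zeta\in E,\ q(\zeta)=0}\sigma(q,\zeta)^{-2}\le Cn .
  \]
  By Markov's inequality and Lemma \ref{le:delocalization}, the expected
  proportion of zeros of $q$ with $\sigma(q,\zeta)<2/n$ is at most $Cn^{-c}$.

  We repeat the net argument of Lemma \ref{le:norm}, with Hoeffding's inequality
  or Gaussian tails in place of Theorem \ref{th:concentration}. It shows that
  $\tn{f}$ and $\tn{g}$ are at most $C_0d\sqrt n$ with probability at least
  $1-2e^{-n}$. On this event, by the choice of $B$,
  \[
  2d^2\,\tn{\eta g}\,\tn{q}\le C_0d^4n\,d^{-B}\le n^{-2}.
  \]
  So Lemma \ref{le:stability} applies with $\varepsilon=1/n$, and
  $\E(1-Z_{1/n}(f)/\cB)\le Cn^{-c}$. With probability at least $1-Cn^{-c}$, we
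  therefore have
  \begin{equation}\label{eq:most_zeros}
    Z_{1/n}(f)\ge7\cB/8 .
  \end{equation}

  Fix an input $f$ satisfying \eqref{eq:most_zeros}, and note that
  $\|f\|\le R=2\sqrt{nN}$. Put $\eta_1=1/(8d^2n^2R^2)$. If $\|g\|\le R$, then by
  Lemma \ref{le:stability} each zero counted in \eqref{eq:most_zeros} continues
  along $f+tg$, $0\le t\le\eta_1$, with singular value at least $1/(2n)$. By
  Lemma \ref{le:uniform}, conditionally on such a $g$, the tracked zero lies on
  one of these paths with probability at least $7/8$. On the other hand, by
  \eqref{eq:trivial} and Lemma \ref{le:uniform},
  \[
  \E\int_{\eta_1}^\infty\sigma(f+tg,\zeta_t)^{-2}dt\le\frac{n}{\eta_1}.
  \]
  Hence, with probability at least $7/8-1/8-e^{-nN}\ge1/2$, we have $\|g\|\le R$
  and the integral in \eqref{eq:steps} is at most $4n^2\eta_1+8n/\eta_1$. Since
  $n,d\le N$, this gives $\p(T_0\le N^C\,|\,f)\ge1/2$. Lemma \ref{le:restart}
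  ends the proof.
\end{proof}

\end{document}
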